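\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\GL}{{\rm GL}}\newcommand{\sgn}{{\rm sgn}}\newcommand{\ev}{{\rm ev}}
\newcommand{\vol}{{\rm vol}}\newcommand{\Pol}{{\rm Pol}}\newcommand{\ii}{\sqrt{-1}}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}
\newcommand{\Lp}{\mathscr L_p}\newcommand{\fu}{\mathfrak u}\newcommand{\fp}{\mathfrak p}

\title[$p$-adic exterior square $L$-functions]{$p$-adic exterior square $L$-functions for ${\rm GL}_N$ over totally real fields}
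\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $p$-adic $L$-functions for the exterior square of ordinary cohomological cuspidal representations of $\GL_N$ over totally real fields, with the factors at $p$ and $\infty$ predicted by Coates and Perrin-Riou. No self-duality is needed. When $N$ is even and the two middle weights coincide, we assume that one central standard $L$-value is non-zero. As a special case we obtain cyclotomic $p$-adic adjoint $L$-functions for Siegel modular forms of any genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Coates and Perrin-Riou conjectured that the critical values of the cyclotomic twists of an ordinary motive are interpolated by a $p$-adic pseudo-measure (\cite{cpr}, \cite{co}). In large degree, most known cases concern standard or Rankin--Selberg $L$-functions.

This paper treats the exterior square $L$-function of a cohomological cuspidal representation $\pi$ of $\GL_N$. The case $N=2$ is that of Hecke $L$-functions. The case $N=3$ over $\Q$ is a theorem of Loeffler and Williams \cite{lw3}. For $N\geq4$ the exterior square has a repeated Hodge number, so even functoriality would not turn it into a cohomological representation. We know of no earlier construction in this range, except when the $L$-function splits into smaller ones.

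We now state the result. Let $F$ be a totally real field with set of embeddings $I_F$, let $p$ be any prime, and fix $\Qb\subset\C$ and $\Qb\subset\Qb_p$. Let $N\geq 3$ and $n=\lfloor N/2\rfloor$. Let $\pi$ be a cohomological cuspidal representation of $\GL_N(\A_F)$ with central character $\omega_\pi$ and weight $\lambda=(\lambda_{\sigma,1}\geq\dots\geq\lambda_{\sigma,N})_{\sigma\in I_F}$. By purity, $w=\lambda_{\sigma,i}+\lambda_{\sigma,N+1-i}$ is independent of $\sigma$ and $i$. Fix a finite-order Hecke character $\eta$ which is unramified above $p$.

Let $\cG$ be the narrow ray class group of $F$ modulo $p^\infty$. We consider the characters $\beta=\eta|\cdot|^j\varphi$, where $j\in\Z$ and $\varphi$ is a finite-order character of $\cG$. We write $\widehat\beta:\cG\to\Qb_p^\times$ for the $p$-adic avatar of $|\cdot|^j\varphi$. We call $\beta$ \emph{critical} if
\begin{equation}\label{eq:crit}
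\beta_\sigma(x)=x^j\sgn(x)^{N+1},\qquad 0\leq -w-j\leq\lambda_{\sigma,i}-\lambda_{\sigma,i+1}\qquad(\sigma\in I_F,\ 1\leq i<N/2).
\end{equation}
Let $\Lambda$ be the direct factor of $\Qb_p\otimes_{\Z_p}\Z_p[[\cG]]$ on which each $-1_\sigma$ acts by $(-1)^{N+1}\eta_\sigma(-1)$. A fraction of elements of $\Lambda$ is \emph{regular} at a character if it has a denominator which does not vanish there.

\begin{thm}\label{thm:main}
Let $S$ be a finite set of places prime to $p\infty$. Assume that
\begin{itemize}
\item $\pi$ is unramified and ordinary above $p$;
\item at each finite $v\notin S$, either $\pi_v$ and $\eta_v$ are unramified, or $\pi_v$ is an essentially tempered subquotient of a principal series;
\item if $N$ is even and $\lambda_{\sigma,n}=\lambda_{\sigma,n+1}$ for some $\sigma$, then $L(\frac{1-w}2,\pi\otimes\alpha_0)\neq0$ for some finite-order $\alpha_0$ unramified outside $S$, $p$ and $\infty$.
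\end{itemize}
Then there are $\Omega\in\C^\times$ and an element $\Lp$ of the total ring of fractions of $\Lambda$ with the following properties.
\begin{enumerate}
\item For every critical $\beta$, the element $\Lp$ is regular at $\widehat\beta$, and
\[
\widehat\beta(\Lp)=\cE_\infty(\beta)\,\cE_p(\beta)\,\frac{L^S(0,\wedge^2\pi\otimes\beta)}{\Omega}\in\Qb .
\]
Here $L^S$ omits the factors at $S$ and $\infty$, and $\cE_\infty,\cE_p$ are the modified Euler factors of Section \ref{sec:set}.
\item If $N$ is odd, or if $\pi$ is not essentially self-dual, then $\Lp\in\Lambda$. In the remaining case, $\Lp$ is regular outside the finite set of $\widehat\beta$ with $\omega_\pi\beta^n=|\cdot|^n$ and $\pi^\vee\cong\pi\otimes\beta|\cdot|^{-1}$.
\end{enumerate}
\end{thm}

The adjoint representation of ${\rm SO}_{2g+1}$ is the exterior square of the standard one. Taking $F=\Q$, $w=0$ and $\lambda_i=k_i-g-1$ for $i\leq g$, we obtain:

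\begin{cor}
Let $f$ be a cuspidal Siegel eigenform of genus $g$, of weight $k_1\geq\dots\geq k_g\geq g+1$ and of level prime to $p$. Let $S$ be the set of primes dividing the level. Assume that the transfer of $f$ to $\GL_{2g+1}$ is cuspidal and ordinary at $p$. Then one bounded measure on $\Z_p^\times$ interpolates $\cE_\infty\cE_pL^S(j,f,{\rm Ad}\otimes\varphi)/\Omega$ for all $\varphi$ of $p$-power conductor with $\varphi_\infty(-1)=(-1)^j$ and
\[
0\leq-j\leq\min(k_1-k_2,\dots,k_{g-1}-k_g,\ k_g-g-1).
\]
\end{cor}

\begin{rem}
\begin{enumerate}
\item The period $\Omega$ is essentially a Betti--Whittaker period divided by one standard $L$-value. We do not compare it with Deligne's period, and we do not restore the Euler factors at $S$. Condition \eqref{eq:crit} describes the left half of the critical range. The functional equation carries the right half to the left half for $\pi^\vee$.
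\item We pair translates of a cuspidal class with a tower of Betti Eisenstein classes of bounded denominators. This scheme is due to Loeffler--Williams (\cite{lw2}, \cite{lw3}), and Namikawa \cite{na} used it over totally real fields without motivic classes. Our Eisenstein classes are those of Nori and Sczech, written as in \cite{bcg}. Their integrality is proved by the argument of Beilinson--Kings--Levin \cite{bkl}. The closest construction in higher rank is that of D.~Liu \cite{liu} for $\GL_n\times\GL_n$ over fields containing a CM field.
\item The pairing is a Bump--Friedberg integral \cite{bf}. We rely on its local theory, established in the recent preprint of Jin--Liu--Sun \cite{jls} and recalled in Theorem \ref{thm:jls}. Our use of open orbit integrals at $p$ and at $\infty$ follows \cite{ls} and \cite{lls}.
\item The main new ingredient is the non-vanishing of the archimedean modular symbol for every $N$ (Theorem \ref{thm:nv}). It plays the role of Sun's theorem \cite{sun} for Rankin--Selberg convolutions. We prove it by computing an intersection number of two cycles in a complex of Whittaker forms. The comparison with harmonic forms is a local analogue of \cite{fr}.
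\end{enumerate}
\end{rem}

Sections \ref{sec:not}--\ref{sec:bf} contain notation, the modified Euler factors and the Bump--Friedberg integral. The cohomology classes are built in Section \ref{sec:coh}. In Section \ref{sec:pL} we construct $\Lp$ and prove Theorem \ref{thm:main}, using local computations which are carried out in Sections \ref{sec:fin} and \ref{sec:inf}.

\section{Notation}\label{sec:not}

\subsection{Basic notation}
Put $d=[F:\Q]$, $m=N-n$ and $b=mn$. Put $s_0=\frac12$ for even $N$ and $s_0=0$ for odd $N$. Let $\psi$ be the character of $F\backslash\A_F$ with $\psi_\sigma(x)=e^{2\pi\ii x}$. All $\gamma$-factors are taken with respect to $\psi$. For a character $\mu=|x|^s\sgn(x)^\epsilon$ of $\R^\times$ we have
\begin{equation}\label{eq:shift}
\gamma(0,\mu)/\gamma(0,\mu x)=s/(2\pi\ii).
\end{equation}

Let $G=\GL_N$, with upper unipotent subgroup $U$ and lower Borel subgroup $\bar B$. Put $\psi(u)=\psi(\sum u_{i,i+1})$ on $U$. Let $H$ be the centralizer of $\theta={\rm diag}((-1)^i)$, and let $U_H=U\cap H$. An element $h\in H$ has blocks $h_o$ and $h_e$ on the odd and the even indices. The block containing the index $N$ has size $m$ and is also denoted by $h_+$. The other one is $h_-$. Let $V$ be the space of row vectors supported on the indices $i\equiv N\bmod 2$, and let $e=(0,\dots,0,1)\in V$. For characters $\alpha,\beta$ and integers $a,j$, put
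\[
\chi_{\alpha,\beta}(h)=\alpha\Bigl(\frac{\det h_o}{\det h_e}\Bigr)\beta(\det h_e),\qquad
\kappa_{a,j}(h)=\Bigl(\frac{\det h_o}{\det h_e}\Bigr)^a(\det h_e)^j .
\]
By \cite[Section 1.3]{jls}, $H$ has an open orbit with trivial stabilizer on $\bar B\backslash G\times V$. We use the base point $(\bar Bz,v_0)$ given there. It has $z\in G(\Z)$, and all $m$ coordinates of $v_0$ are $1$.

Over a local field, let $I(\nu)=\{f: f(\bar bg)=\nu(\bar b)f(g)\}$ be the unnormalized smooth principal series. Its normalized parameters are $\xi_i=\nu_i|\cdot|^{(N+1)/2-i}$. Let $W_f(g)=\int_Uf(ug)\psi^{-1}(u)du$ be the Jacquet integral, defined by holomorphic continuation.

\subsection{Algebraic representations}
For dominant $\lambda\in\Z^N$, let $\cF_\lambda$ be the space of regular functions $P$ on $G$ with $P(\bar bg)=\lambda(\bar b)P(g)$. Evaluation at $g$ is denoted by $\ev_g\in\cF_\lambda^\vee$. Thus $\ev_1$ is a lowest weight vector. Put $d_i=\lambda_i-\lambda_{i+1}$.

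\begin{lem}\label{lem:branch}
Suppose that $\lambda_i+\lambda_{N+1-i}=w$ for all $i$. Put $y=-a-\lambda_{n+1}$ and $k=-w-j$. If $0\leq y\leq d_n$ and $0\leq k\leq d_i$ for $1\leq i<N/2$, then there is a regular function $\Delta_{a,j}$ on $G\times V$, defined over $\Q$, with
\[
\Delta_{a,j}(\bar bgh,vh)=\lambda(\bar b)\kappa_{a,j}(h)^{-1}\Delta_{a,j}(g,v),\qquad \Delta_{a,j}(z,v_0)=1 .
\]
\end{lem}
\begin{proof}
Let $g_i$ be the rows of $g$. Let $g_i^+$ be the part of $g_i$ in $V$, and let $g_i^-$ be the remaining part. Define non-zero polynomials
\begin{gather*}
A_i=\det(g_1,\dots,g_{N-i},g_1\theta,\dots,g_i\theta),\qquad
B_i=\det(g_1,\dots,g_{N-1-i},g_1\theta,\dots,g_i\theta,v),\\
C_+=\det(g_1^+,\dots,g_m^+),\quad C_-=\det(g_1^-,\dots,g_n^-),\quad C_0=\det(g_1^+,\dots,g_{m-1}^+,v).
\end{gather*}
In terms of the fundamental weights, their $\bar B$-weights are $\varpi_i+\varpi_{N-i}$, $\varpi_i+\varpi_{N-1-i}$, $\varpi_m$, $\varpi_n$, $\varpi_{m-1}$. Their $H$-characters are $\det h$, $\det h$, $\det h_+$, $\det h_-$, $\det h_+$. Since $d_i=d_{N-i}$, the function
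\[
{\det}^{\lambda_N}\prod_{i=1}^{n-1}A_i^{d_i-k}\prod_{i=0}^{m-2}B_i^k\times
\begin{cases}C_0^k\,C_+^{d_n-y}\,C_-^y&(N\text{ even}),\\ C_0^y\,C_+^{d_n-k}\,C_-^{d_n-y}&(N\text{ odd})\end{cases}
\]
has the required equivariance. It does not vanish on the open orbit, so we can normalize it.
\end{proof}

\section{Settings and modified Euler factors}\label{sec:set}

The weight of $\pi$ is normalized so that $\pi_\sigma\otimes\cF_{\lambda_\sigma}^\vee$ has non-zero relative Lie algebra cohomology. Then $\pi\otimes|\cdot|^{-w/2}$ is unitary. The component $\pi_\sigma$ is the irreducible generic quotient of $I(\lambda_\sigma\cdot(\sgn\det)^{e_\sigma})$ for some $e_\sigma\in\{0,1\}$, and we take $e_\sigma=0$ for even $N$ (\cite{cl}, \cite{lls}).

The parameter of $\pi_\sigma$ has $n$ distinct two-dimensional summands, each of determinant $x^w\sgn^N$. For odd $N$ it has the further summand $x^{w/2}\sgn^{n+e_\sigma}$. For critical $\beta$, the parameter of $\wedge^2\pi_\sigma\otimes\beta_\sigma$ therefore contains $n$ copies of $x^{w+j}\sgn$. The rest contributes the factors $\Gamma_\C(s+k_{\sigma,il})$, where
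\[
k_{\sigma,il}=\lambda_{\sigma,i}+\lambda_{\sigma,l}+N+1-i-l+j\geq1,\qquad (i,l)\in\mathcal P:=\{i<l,\ i+l\leq N\}.
\]

\noindent{\bf (Ordinarity)} Write $F_p=F\otimes\Q_p$, and regard $\lambda$ as a $\Qb_p$-valued character of the diagonal torus of $G(F_p)$. The unramified representation $\pi_p$ is \emph{ordinary} if $\pi_p=I(\nu)$ for a character $\nu$ such that $\nu\lambda$ takes unit values. We fix this $\nu$, with normalized parameters $\xi_{v,i}$.

\noindent{\bf (Modified Euler factors)} The recipe of \cite{co} gives, up to a constant independent of $\beta$,
\begin{align*}
\cE_\infty(\beta)&=\prod_{\sigma\in I_F}\prod_{(i,l)\in\mathcal P}\frac{\Gamma(k_{\sigma,il})}{(2\pi\ii)^{k_{\sigma,il}}},\\
\cE_p(\beta)&=\prod_{v\mid p}\Bigl(L(s,\wedge^2\pi_v\otimes\beta_v)\prod_{(i,l)\in\mathcal P}\gamma(s,\xi_{v,i}\xi_{v,l}\beta_v)\Bigr)^{-1}\Big|_{s=0}.
\end{align*}
In Theorem \ref{thm:main}, the product $\cE_pL^S$ is formed before $s$ is set to $0$. The proof shows that its value is finite.

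\section{Integral expression of exterior square $L$-functions}\label{sec:bf}

Let $\chi=\chi_{\alpha,\beta}$. For a Whittaker function $W$ and a Schwartz function $\Phi$ on $V$ over a local field, put
\[
Z(W,\Phi,\chi)=\int_{U_H\backslash H}W(h)\Phi(eh)\chi(h)dh,\qquad
Z^\circ=\frac{Z}{L(s_0,\pi_v\otimes\alpha)L(0,\wedge^2\pi_v\otimes\beta)} .
\]
For unramified data, $Z^\circ=1$. Let $\phi\in\pi$ be a factorizable cusp form, and let $\Phi$ be a factorizable adelic Schwartz function with $\Phi(0)=\widehat\Phi(0)=0$. Then
\begin{equation}\label{eq:bf}
\int_{H(F)\backslash H(\A_F)}\phi(h)\sum_{v\in V(F)}\Phi(vh)\,\chi(h)\,dh=\prod_vZ(W_{\phi,v},\Phi_v,\chi_v).
\end{equation}
This is the identity of \cite{bf}; its unfolding is unaffected by the characters. By Poisson summation and the rapid decay of $\phi$, the left side converges for all $\chi$. The right side is defined by continuation.

\begin{thm}[{\cite[Theorems 1.1 and 1.6]{jls}}]\label{thm:jls}
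Over a local field of characteristic zero, the following hold.
\begin{enumerate}
\item Let $\pi_v$ be an irreducible generic subquotient of a principal series. Then $Z^\circ$ is entire in $(\alpha,\beta)$. If $\pi_v$ is essentially tempered, then for each $(\alpha,\beta)$ there are $W,\Phi$ with $Z^\circ\neq0$.
\item For such $\pi_v$, put $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element. Let $\widehat\Phi$ be the Fourier transform for $\psi^{(-1)^N}$. Then
\[
Z(\widetilde W,\widehat\Phi,\chi^{-1}|\det h_+|)=\pm\gamma(s_0,\pi_v\otimes\alpha)\gamma(0,\wedge^2\pi_v\otimes\beta)Z(W,\Phi,\chi).
\]
\item Every connected component of the space of parameters $(\nu,\alpha,\beta)$ contains a non-empty open tube on which, for all $f\in I(\nu)$ and all $\Phi$,
\[
\int_Hf(zh)\Phi(v_0h)\chi(h)dh=\mathbf g(\nu,\chi)Z(W_f,\Phi,\chi),
\]
with both integrals absolutely convergent. Here, up to a constant depending on the Haar measures,
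\[
\mathbf g(\nu,\chi)=\nu(t_0)\chi(h_0)\prod_{i\leq n}\gamma(s_0,\xi_i\alpha)\prod_{(i,l)\in\mathcal P}\gamma(0,\xi_i\xi_l\beta),
\]
where $t_0,h_0$ are diagonal matrices with entries $\pm1$ which depend only on $N$.
\end{enumerate}
\end{thm}

In \cite{jls} the character $\alpha$ is a power of $|\cdot|$. The form above follows on twisting the representation by $\alpha$.

\section{Cohomology classes}\label{sec:coh}

From now on, $\cO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$. Let $\cO_p=\cO_F\otimes\Z_p$. Let $K_r\subset G(\cO_p)$ and $H_r\subset H(\cO_p)$ be the principal congruence subgroups of level $p^r$, for $r\geq1$.

\subsection{Eisenstein classes}
Let $\mathbb V$ be an oriented real vector space. A Euclidean metric on $\mathbb V$ sends $\zeta\in\mathbb V^*$ to a vector $\zeta^\sharp\in\mathbb V$. On the space of pairs consisting of a metric and a vector $x\in\mathbb V$, put
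\begin{equation}\label{eq:thom}
\tau=\int_{\mathbb V^*}e^{2\pi\ii\langle\zeta,x+\ii\zeta^\sharp\rangle}\bigwedge_ld(x_l+\ii\zeta^\sharp_l)\;d\zeta .
\end{equation}
This is a Thom form of Mathai--Quillen type. It is closed, because each integrand is the pull-back of a holomorphic form of top degree. Its coefficients are polynomials times a Gaussian in $x$, and its integral over $\mathbb V$ is $1$. The group $\GL(\mathbb V)$ acts on it by $\sgn\det$, and it is multiplicative for orthogonal sums.

Take $\mathbb V=V(F_\infty)$, of dimension $M=md$. Let $D_H^+$ be the quotient of $H(F_\infty)^0$ by its standard maximal compact subgroup. A point $h$ defines the metric $|xh|$. Let $D_H=D_H^+/\R_{>0}$, where $\R_{>0}$ is embedded diagonally in the centre. Then $\dim D_H=db+M-1$.

Let $\Phi_r$ be the characteristic function of $C_r=v_0+p^rV(\cO_p)$. Let $\Phi^p$ be a $\Z$-valued Schwartz function on $V(\A_F^{p\infty})$ with $\int\Phi^p=0$, and put $\Phi=\Phi^p\otimes\Phi_r$. Let $\Gamma\subset H(F)\cap H(F_\infty)^0$ be a neat arithmetic group which fixes $\Phi$ and lies in $H_r$. Let $\Pol_k$ be the space of polynomials of degree at most $k$ on $\prod_\sigma V$. Integrating along the fibres of $D_H^+\to D_H$, we define a $\Pol_k^\vee$-valued form of degree $M-1$:
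\[
E_k(\Phi)=\int_{\R_{>0}}\sum_{v\in V(F)}\Phi(v)\,\ev_v\otimes\tau|_{x=v}.
\]

\begin{prop}\label{prop:eis}
The form $E_k(\Phi)$ is closed and of moderate growth, and its class is defined over $\Qb$. This class comes from a class in $H^{M-1}(\Gamma,\Pol_k(\cO)^\vee)$ whose reduction modulo $p^r$ is $\epsilon_r\otimes\ev_{v_0}$. Here $\epsilon_r\in H^{M-1}(\Gamma,\Z/p^r)$ does not depend on $k$.
\end{prop}
\begin{proof}
Choose a $\Gamma$-stable lattice $\mathfrak L$ of periods of $\Phi$ with $\mathfrak L_p=p^rV(\cO_p)$. Let $\Sigma$ be the support of $\Phi$ in $V(F)$. Then $0\notin\Sigma$, the set $\Sigma/\mathfrak L$ is finite, and $\sum_{\Sigma/\mathfrak L}\Phi=0$.

Replace $\tau|_{x=v}$ by $\tau|_{x=v-x'}$, where $x'\in\mathbb V\setminus\Sigma$ is a variable. For large metrics the sum decays rapidly because of the Gaussian. For small metrics we apply Poisson summation to each coset of $\mathfrak L$. The zero frequencies cancel, and the other terms decay rapidly. The same estimates give moderate growth. We obtain closed forms on $D_H\times(\mathbb V\setminus\Sigma)$ which are equivariant for $\widetilde\Gamma=\Gamma\ltimes\mathfrak L$ and compatible as $k$ varies. With a suitable orientation their residue at $v$ is $\Phi(v)\ev_v$, and their restriction to $x'=0$ is $E_k(\Phi)$.

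For any $\widetilde\Gamma$-module $\mathcal M$ there is a Gysin sequence
\[
H^{M-1}(\widetilde\Gamma,\mathcal M)\to H^{M-1}_{\widetilde\Gamma}(\mathbb V\setminus\Sigma,\mathcal M)\to{\rm Map}(\Sigma,\mathcal M)^{\widetilde\Gamma}\to H^M(\widetilde\Gamma,\mathcal M).
\]
Let $\mathcal M$ be either $\varprojlim\Pol_k^\vee$ over a field of characteristic zero, or the module of $\Z_p$-valued measures on $C_r$. In both cases $\mathcal M$ is a power series ring in $M$ variables $T_l$, on which a basis of $\mathfrak L$ acts by the $1+T_l$. By the Koszul complex, $H^i(\mathfrak L,\mathcal M)=0$ for $i<M$, and the total mass identifies $H^M(\mathfrak L,\mathcal M)$ with the coefficient ring. Hence a class is determined by its residues, and every equivariant residue of total mass zero on $\Sigma/\mathfrak L$ occurs. In the first case cohomology commutes with the inverse limit, since all the groups for finite $k$ have finite dimension.

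Uniqueness shows that our system of de Rham classes is rational. It also shows that this system is the image of the measure-valued class with residues $\Phi(v)\delta_v$. Restrict the latter class to $x'=0$, and let $\epsilon_r$ be its total mass modulo $p^r$. An integral polynomial is constant modulo $p^r$ on $C_r$, which gives the congruence.
\end{proof}

\subsection{Cuspidal classes}\label{sec:cusp}
Fix $\sigma$ for a moment. Let $\pi_0$ be the generic quotient of $I(\nu_0)$, where $\nu_0=(\sgn\det)^{e_\sigma}$. It is tempered. Let $\fp$ be the space of symmetric matrices of trace zero. The space ${\rm Hom}_{{\rm SO}(N)}(\wedge^b\fp,\pi_0)$ consists of cocycles. It has a basis of elements $\omega^\delta$ on which ${\rm O}(N)$ acts by $\det^\delta$. Here $\delta\in\{0,1\}$ for even $N$, and $\delta=e_\sigma$ for odd $N$ (\cite{cl}, \cite{lls}).

Multiplication $I(\nu_0)\otimes\cF_{\lambda_\sigma}\to I(\nu_0\lambda_\sigma)$ descends to a map $\pi_0\otimes\cF_{\lambda_\sigma}\to\pi_\sigma$. Indeed, tensoring with $\cF_{\lambda_\sigma}$ cannot create a generic constituent. Thus $\omega^\delta$ gives a cocycle with values in $\pi_\sigma\otimes\cF_{\lambda_\sigma}^\vee$.

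Fix $\delta=(\delta_\sigma)$ and take the product of these cocycles. Put $\cF_\lambda=\otimes_\sigma\cF_{\lambda_\sigma}$ and
\[
X_K=G(F)\backslash G(\A_F)/{\rm SO}(N)^d\,\R_{>0}K .
\]
To a $K$-fixed Whittaker function $W$ of $\pi_{\rm fin}$ we have attached a rapidly decreasing closed form. By \cite{bo} it defines a class in $H_c^{db}(X_K,\cF_\lambda^\vee)$. We divide these classes by a Betti--Whittaker period and call the result $c(W)$. Then $c(W)$ is defined over $\Qb$ whenever $W$ is $\Qb$-valued (\cite{cl}, \cite{rs}).

Let $f_r^0\in I(\nu)=\pi_p$ be supported on $\bar BK_r$ and equal to $1$ on $K_r$. Put $f_r(g)=f_r^0(gz^{-1})$.

\begin{prop}\label{prop:cusp}
Let $W^p$ be $\Qb$-valued and fixed by a neat group $K^p$. After $W^p$ is multiplied by a power of $p$, the following holds for all $r$. The class $c(W^p\otimes W_{f_r})$ comes from a class in $H_c^{db}(X_{K^pK_r},\cF_\lambda(\cO)^\vee)$ whose reduction modulo $p^{r-1}$ is $c_r\otimes\ev_z$, with $c_r\in H_c^{db}(X_{K^pK_r},\cO/p^{r-1})$.
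\end{prop}
\begin{proof}
Scale $W^p$ so that the single class attached to $f_1^0$ is integral. Put $t={\rm diag}(p^{N-1},\dots,p,1)^{r-1}$. Restricting functions to $U$, we see that
\[
f_r^0=\nu(t)^{-1}\sum_uut\cdot f_1^0,\qquad u\in(U\cap K_r)/t(U\cap K_1)t^{-1}.
\]
These $u$ also represent $K_r/(K_r\cap tK_1t^{-1})$. Up to the unit $(\nu\lambda)(t)^{-1}$, the class of $f_r^0$ is thus obtained from that of $f_1^0$ in three steps: pull back by $t$, apply $\lambda(t)t$ to the coefficients, and take the trace to level $K_r$.

The operator $\lambda(t)t$ fixes $\ev_1$ and is divisible by $p^{r-1}$ on every other weight space. Also, $K_r$ acts trivially on the coefficients modulo $p^r$. This proves the claim for $f_r^0$ and $\ev_1$. Now translate by $z^{-1}\in G(\Z)$.
\end{proof}

\section{$p$-adic exterior square $L$-functions}\label{sec:pL}

\subsection{Auxiliary data}
We call a Hecke character $\alpha$ \emph{admissible} if it has the following three properties.
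\begin{itemize}
\item $\alpha_\sigma=x^a\sgn^{n+1+\delta_\sigma}$ for all $\sigma$, where $-\lambda_{\sigma,n}\leq a\leq-\lambda_{\sigma,n+1}$ and $\delta$ is as in Section \ref{sec:cusp}.
\item Outside $S$ and $p$, it is unramified wherever $\pi$ is.
\item $C(\alpha)=L^{S\cup\{v\mid p\}}(s_0,\pi\otimes\alpha)\prod_{v\mid p}\prod_{i\leq n}\gamma(s_0,\xi_{v,i}\alpha_v)^{-1}$ is finite and non-zero.
\end{itemize}

\begin{lem}\label{lem:alpha}
An admissible $\alpha$ exists. If $N$ or $w$ is odd, we can choose it so that almost all of its twists by finite-order characters of the cyclotomic $\Z_p$-extension are admissible.
\end{lem}
\begin{proof}
In the unitary normalization, the $L$-value is taken at $s_1=s_0+a+w/2$.

For odd $N$, take $a=-w/2$, so that $s_1=0$. We obtain the required signs from the finite-order part of $\omega_\pi$ and a Dirichlet character of $p$-power conductor composed with the norm. The one-dimensional summand of the parameter of $\pi_\sigma\otimes\alpha_\sigma$ is then $\sgn$, so the archimedean $L$-factor is finite. For even $N$ with $\lambda_{\sigma,n}>\lambda_{\sigma,n+1}$ for all $\sigma$, take $a=-\max_\sigma\lambda_{\sigma,n+1}$, so that $s_1\geq1$. This covers odd $w$. In both cases the completed $L$-value is non-zero, by \cite{js} and the functional equation. The local factors at $S$ and $p$ are finite and non-zero for almost all cyclotomic twists.

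In the remaining case take $\alpha=\alpha_0|\cdot|^{-w/2}$, so that $s_1=\frac12$. The local factors are finite and non-zero, because the exponents of a unitary generic representation lie in $(-\frac12,\frac12)$.
\end{proof}

Fix an admissible $\alpha$. A \emph{test datum} is a choice of a $\Qb$-valued $W_v$ and a $\Z$-valued $\Phi_v$ for each $v\nmid p\infty$, subject to three conditions. Almost all of them are the unramified ones; those at $v\in S$ are as in Lemma \ref{lem:S}; and $\int\Phi_v=0$ for at least one $v$.

For $v\notin S$, the integral $Z(W_v,\Phi_v,\chi_{\alpha,\beta})$ is a rational function of $(\beta\eta^{-1})_v(\varpi_v)$ over $\Qb$, where $\varpi_v$ is a uniformizer. By Theorem \ref{thm:jls} (1), the normalized integral $Z^\circ$ is a Laurent polynomial $P_v$ in this variable. We put
\[
P=\prod_{v\notin S,\ v\nmid p\infty}P_v([\varpi_v])\in\Lambda .
\]

\subsection{Cup products and bounded measures}
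Put $\mathcal V(\beta)=\cE_\infty(\beta)\cE_p(\beta)L^S(0,\wedge^2\pi\otimes\beta)$.

\begin{prop}\label{prop:meas}
There is $\Omega_\alpha\in\C^\times$ with the following property. For every test datum there is $\mu\in\Lambda$ such that $\widehat\beta(\mu)=\widehat\beta(P)\mathcal V(\beta)/\Omega_\alpha\in\Qb$ for all critical $\beta$.
\end{prop}
\begin{proof}
Choose an open subgroup $J\subset K^p\cap H(\A_F^{p\infty})$ which fixes $\Phi^p$ and on which $\chi_{\alpha,\eta}$ is trivial. The locally symmetric space of $H$ of level $JH_r$ maps properly to $X_{K^pK_r}$. Its components are $Y_y=\Gamma_y\backslash D_H$. By weak approximation they have representatives $y\in H(\A_F^{p\infty})$.

Let $\beta$ be critical and $\chi=\chi_{\alpha,\beta}$. For large $k$, Lemma \ref{lem:branch} gives a $\Gamma_y$-invariant element $\Delta=\otimes_\sigma\Delta_{a,j}$ of $\cF_\lambda\otimes\Pol_k$. Put $\Phi_y(v)=(\Phi^p\otimes\Phi_r)(vy)$ and
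\[
I_r(\beta)=\sum_y\chi(y)\int_{Y_y}\bigl\langle c(W^p\otimes W_{f_r})\cup E_k(\Phi_y),\Delta\bigr\rangle\in\Qb .
\]

We first compute this number. By \cite{bo}, it is the integral of the wedge product of the two forms. Undo the integration over $\R_{>0}$. At a point $h_\infty$, the equivariance of $\Delta$ contributes the factor $\prod_\sigma\kappa_{a,j}(h_\sigma)$, which equals $\chi(h_\infty)$ on $H(F_\infty)^0$. Hence $I_r(\beta)$ is a fixed constant times $\vol(JH_r)^{-1}$ times the integral \eqref{eq:bf}, formed with the archimedean tensors $\Xi_{a,j}$ of Section \ref{sec:archint}.

Now apply Lemma \ref{lem:S} and Propositions \ref{prop:p} and \ref{prop:inf}. The sign $\prod_{v\mid p\infty}\chi_v(h_0)=\prod_{v\nmid p\infty}\chi_v(h_0)$ does not depend on $\beta$. The standard $L$-function contributes $C(\alpha)\neq0$. So, for $r$ large in terms of $\beta$,
\begin{equation}\label{eq:Ir}
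I_r(\beta)=c\,\widehat\beta(P)\mathcal V(\beta)/\Omega_\alpha .
\end{equation}
Here $\Omega_\alpha\in\C^\times$ depends only on $\alpha$, and $c\in\Qb^\times$ is independent of $r$ and $\beta$.

Next, let $m_r(y)\in\cO$ be any lift of $\int_{Y_y}c_r\cup\epsilon_r\in\cO/p^{r-1}$. The values $\chi_{\alpha,\eta}(y)$ are $p$-adic units, so
\[
\mu_r=\sum_ym_r(y)\chi_{\alpha,\eta}(y)[\det y_e]\in\cO[[\cG]].
\]
Since $\Delta(z,v_0)=1$, Propositions \ref{prop:eis} and \ref{prop:cusp} give $\widehat\beta(\mu_r)\equiv I_r(\beta)\bmod p^{r-r_0}$. The constant $r_0$ accounts for the denominators of the finitely many $\Delta$. The ring $\cO[[\cG]]$ is compact, so $(\mu_r)$ has a limit point. By \eqref{eq:Ir}, its image in $\Lambda$, divided by $c$, is the required $\mu$.
\end{proof}

\subsection{Interpolation formula}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\vartheta=\omega_\pi\alpha^{m-n}\eta^n|\cdot|^{-m}$. Let $x$ be a character of $\Lambda$. Let $\mathfrak l\notin S$ be a place prime to $p\infty$ at which $\pi$, $\eta$ and $\psi$ are unramified. By Lemma \ref{lem:aux} (1) and (2), there is a test datum with
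\begin{equation}\label{eq:smooth}
P=P'\cdot\bigl(1-\vartheta(\varpi_{\mathfrak l})[\varpi_{\mathfrak l}]^n\bigr),\qquad x(P')\neq0 .
\end{equation}
This $P$ is not a zero divisor, because each $[\varpi_v]$ has infinite order in $\cG$.

Suppose that $x=\widehat\beta$ is critical. The real exponent of $\vartheta\beta^n$ is $n(w+j)-m<0$, so $x(P)\neq0$. Thus $\mathcal V(\beta)$ is finite, and $\mathcal V(\beta)/\Omega_\alpha$ is algebraic for every admissible $\alpha$. We may assume that $\mathcal V$ is not identically zero, since otherwise we take $\Lp=0$. Then all the $\Omega_\alpha$ agree up to $\Qb^\times$.

Fix one $\alpha$ and one datum as in \eqref{eq:smooth}. Put $\Omega=\Omega_\alpha$ and $\Lp=\mu/P$. An element of $\Lambda$ which vanishes at all critical characters is zero; the characters with $j=-w$ already suffice. Therefore the ideal $\mathfrak I=\{Q\in\Lambda:Q\Lp\in\Lambda\}$ contains the element $P$ of every test datum, for every admissible $\alpha$. Moreover $P\Lp$ takes the value $\widehat\beta(P)\mathcal V(\beta)/\Omega$ at every critical $\beta$. This proves (1).

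Every maximal ideal of $\Lambda$ is the kernel of a character. Suppose that the character $x$ kills $\mathfrak I$. By \eqref{eq:smooth}, $x([\varpi_{\mathfrak l}])^n=\vartheta(\varpi_{\mathfrak l})^{-1}$ for almost all $\mathfrak l$. If $N$ is odd, this cannot hold for two different admissible $\alpha$. Hence $\mathfrak I=\Lambda$ by Lemma \ref{lem:alpha}.

If $N$ is even, the same relation forces $x=\widehat\beta$ with $j=1-w$ and $\omega_\pi\beta^n=|\cdot|^n$. We may also use at $\mathfrak l$ any pair with $\int\Phi_{\mathfrak l}=0$, and $P_{\mathfrak l}$ must vanish at $x$ for all of them. Lemma \ref{lem:aux} (3) and strong multiplicity one now give $\pi^\vee\cong\pi\otimes\beta|\cdot|^{-1}$. This proves (2).
\end{proof}

\section{Local integrals at finite places}\label{sec:fin}

\subsection{At places in $S$}
\begin{lem}\label{lem:S}
For $v\in S$ there are a $\Qb$-valued $W_v$ and a $\Z$-valued $\Phi_v$ such that $Z(W_v,\Phi_v,\chi)$ is the same non-zero constant for all unramified twists $\chi$ of $\chi_{\alpha,\eta}$.
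\end{lem}
\begin{proof}
Let $Q\subset G(F_v)$ be the stabilizer of $e$, and let $Q'$ be a deep principal congruence subgroup of $Q$. By the theorem of Gelfand--Kazhdan on Kirillov models, we can choose $W_v$ whose restriction to $Q$ is supported on $UQ'$ and equals $1$ on $Q'$. Let $\Phi_v$ be the characteristic function of a sufficiently small ball around $e$. Then $Z$ is a positive constant times $\int_{U_H\backslash(Q\cap H)}W_v\chi$. Uniqueness in the Iwahori decomposition gives $UQ'\cap H=U_H(Q'\cap H)$. So this integral is a volume.
\end{proof}

\subsection{At the other places prime to $p$}
\begin{lem}\label{lem:aux}
Let $v\notin S$ and $v\nmid p\infty$. In {\rm (2)} and {\rm (3)}, assume that $\pi_v,\eta_v,\psi_v$ are unramified.
\begin{enumerate}
\item The polynomials $P_v$ have no common zero in $\Qb_p^\times$.
\item Let $W_v$ be the normalized spherical vector and $\Phi_v={\bf 1}_{V(\cO_v)}-q_v^m{\bf 1}_{\varpi_vV(\cO_v)}$. Then $\int\Phi_v=0$ and $P_v(X)=1-\vartheta(\varpi_v)X^n$.
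\item Let $N$ be even and $j=1-w$. Suppose that $Z^\circ(W,\Phi,\chi_{\alpha,\beta})=0$ for all admissible $\alpha$, all $W$, and all $\Phi$ with $\int\Phi=0$. Then $\pi_v^\vee\cong\pi_v\otimes\beta|\cdot|^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) In the unramified case, the spherical data give a monomial, which accounts for the conductor of $\psi_v$. In the tempered case, Theorem \ref{thm:jls} (1) shows that there is no common zero in $\C^\times$. So the $P_v$ generate the unit ideal of $\Qb[X^{\pm1}]$.

(2) Substitute $\varpi_vh$ for $h$ in the second term, and note that $\chi$ restricts to $\alpha^{m-n}\beta^n$ on the centre.

(3) We have $Z^\circ=\ell(W)\int\Phi$ with $\ell\neq0$. The functional $\ell$ transforms under $H$ by $\mu_1(\det h_o)\mu_2(\det h_e)$, where $\mu_1=\alpha^{-1}$ and $\mu_2=\alpha\beta^{-1}|\cdot|$. Write $\pi_v$ as a principal series with normalized parameters $\xi_i$, and filter it by the $H$-orbits on $\bar B\backslash G$, as in \cite{ma}. Some orbit carries an equivariant functional. An orbit determines an involution $\iota$ of $\{1,\dots,N\}$.

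If $\iota(i)=i$, Frobenius reciprocity requires $\xi_i=\mu_1|\cdot|^c$ or $\xi_i=\mu_2|\cdot|^c$, with $c$ in a fixed finite subset of $\frac12+\Z$. For even $w$ this contradicts the bound on the exponents of $\pi_v$. For odd $w$ we exclude it by twisting $\alpha$ as in Lemma \ref{lem:alpha}.

Hence $\iota$ has no fixed point. Then it fixes no root, so the modulus character of the stabilizer is the square root of that of $\bar B$. Frobenius reciprocity now gives $\xi_i\xi_{\iota(i)}=\mu_1\mu_2=\beta^{-1}|\cdot|$ for all $i$.
\end{proof}

\subsection{At $p$-adic places}
\begin{prop}\label{prop:p}
There is a constant $C_p>0$ such that, for $r$ large in terms of the conductor of $\chi$,
\[
Z(W_{f_r},\Phi_r,\chi_p)=C_p\,\vol(H_r)\prod_{v\mid p}\mathbf g(\nu_v,\chi_v)^{-1}.
\]
\end{prop}
\begin{proof}
The support of $f_r\otimes\Phi_r$ is the ball of radius $p^{-r}$ around $(\bar Bz,v_0)$. The orbit map of $H(F_p)$ is an analytic open embedding, and the absolute value of its Jacobian is constant near $1$. For large $r$, the inverse image of the ball is therefore a small compact neighbourhood of $1$ of volume $C_p\vol(H_r)$. On it we have $f_r(zh)\Phi_r(v_0h)\chi(h)=1$. All this is unchanged by unramified twists of $\nu$ and $\chi$. Apply Theorem \ref{thm:jls} (3) and continue meromorphically.
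\end{proof}

\section{Local integral at infinite places}\label{sec:inf}

Fix $\sigma$ and drop it from the notation. All groups in this section are real.

\subsection{Whittaker forms}
Let $G^1={\rm SL}_N(\R)$ and $K={\rm SO}(N)$. Write $D=G^1/K=U\times A$, where $A$ is the positive diagonal torus. On $A$ we use the coordinates $t_i=\log y_i$, with $y_i=a_i/a_{i+1}$ for $1\leq i<N$. Let $X_i=E_{i,i+1}\in\fu={\rm Lie}\,U$, and let $\rho$ be half the sum of the positive roots. We regard elements of $\fu$ as left-invariant vector fields on $U$.

A \emph{$\psi$-form} is a differential form on $D$ on which left translation by $U$ acts through $\psi$. The product of a $\psi$-form and a $\psi^{-1}$-form of complementary degree can be integrated over $U\backslash D$. Let $\cH_k$ be the space of $\psi$-forms $\phi$ such that $(1+|t|)^k\phi$ is square integrable modulo $U$. We use the same notation for $\psi^{-1}$. Put $\cD=d+d^*$. We call $\phi$ \emph{rapid} if $\cD^i\phi\in\cH_k$ for all $i$ and $k$.

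For $\mathsf z\in\wedge\fu$, let $[\mathsf z]=\psi^{\pm1}(u)\,\iota_{\mathsf z}\vol_U$, where $\iota$ denotes contraction. If $\mathsf z$ has weight $\mu$, then the $L^2$-density of $[\mathsf z]$ is a constant times $a^{2(\rho-\mu)}dt$. We say that $[\mathsf z]$ has \emph{size} $a^{\rho-\mu}$.

Let $L=H\cap\GL_{N-1}$, and let $\fu_H,\fu_L$ be the Lie algebras of $U_H$ and $U\cap L$. They lie in $\fu'=[\fu,\fu]$, and
\begin{equation}\label{eq:dim}
\dim\fu-\dim\fu_H=b=\dim\fu_L+N-1,\qquad \dim\fu_H+\dim\fu_L=\dim\fu' .
\end{equation}
Let $\mathsf z_H,\mathsf z_L$ generate their top exterior powers. Let $\delta_H=[\mathsf z_H]$, formed with $\psi$, and $\delta_L=[\mathsf z_L]$, formed with $\psi^{-1}$. Both are closed, since $\fu_H$ and $\fu_L$ are nilpotent subalgebras on which $d\psi$ vanishes.

The difference $\rho-{\rm wt}(\mathsf z_H)$ is $0$ for odd $N$. For even $N$ it is half the sum of the simple roots of odd index. To obtain $\rho-{\rm wt}(\mathsf z_L)$, we add the roots $(i,N)$ with $i\equiv N\bmod 2$. So, in the basis of simple roots,
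\begin{equation}\label{eq:wt}
\rho-{\rm wt}(\mathsf z_H)\text{ has coefficients}\geq0,\qquad \rho-{\rm wt}(\mathsf z_L)\text{ has coefficients}\geq\tfrac12 .
\end{equation}

In the Whittaker model, $\omega^\delta$ defines a closed $\psi$-form $\omega$ of degree $b$ on $D$. Exactly one constituent $\pi_0^+$ of $\pi_0|_{G^1}$ is $\psi$-generic. The space ${\rm Hom}_K(\wedge^b\fp,\pi_0^+)$ is a line. It is spanned by $\omega$, because ${\rm O}(N)$ permutes the constituents transitively.

\begin{thm}\label{thm:nv}
We have $\int_{U\backslash D}\omega\wedge\delta_L\neq0$.
\end{thm}

The theorem follows at once from the next two lemmas.

\subsection{An intersection number}
\begin{lem}\label{lem:int}
There are a smooth closed $\psi$-form $\widetilde\delta_H\in\cH_{-N}$ of degree $b$ and a rapid closed $\psi^{-1}$-form $\widetilde\delta_L$ such that
\[
\int\omega\wedge\widetilde\delta_L=\int\omega\wedge\delta_L,\qquad \int\widetilde\delta_H\wedge\widetilde\delta_L\neq0 .
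\]
\end{lem}
\begin{proof}
The Lie derivative $\mathcal L_i$ along $X_i$ sends $[\mathsf z]$ to $[(c+{\rm ad}X_i)\mathsf z]$, where $c=\pm2\pi\ii$. It is therefore invertible. By Cartan's formula, $\mathsf h_i=\iota_{X_i}\mathcal L_i^{-1}$ satisfies $d\mathsf h_i+\mathsf h_id=1$. Note that $\mathsf h_i$ changes weights only by multiples of the $i$-th simple root.

Let $\varrho_i$ be a smooth function of $t_i$ which is $0$ near $-\infty$ and $1$ near $+\infty$. Consider the chain maps
\[
R_i=1-d\circ\varrho_i\mathsf h_i-\varrho_i\mathsf h_i\circ d=(1-\varrho_i)-d\varrho_i\wedge\mathsf h_i .
\]
For $*=H$ or $L$, put
\[
\widetilde\delta_*=R_1\cdots R_{N-1}\delta_*=\sum_{J\subset\{1,\dots,N-1\}}\pm\prod_{i\notin J}(1-\varrho_i)\bigwedge_{i\in J}d\varrho_i\wedge\Bigl(\prod_{i\in J}\mathsf h_i\Bigr)\delta_* .
\]
On the support of the term $J$, the coordinate $t_i$ is bounded for $i\in J$ and bounded above for $i\notin J$. By \eqref{eq:wt}, $\widetilde\delta_H$ has bounded size, and the size of $\widetilde\delta_L$ decays exponentially in $|t|$. In an orthonormal frame, $\cD$ is a polynomial in the $\partial/\partial t_i$ and the $y_i$. Hence $\widetilde\delta_L$ is rapid.

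We have $\delta_L-\widetilde\delta_L=d\sum_i\varrho_i\mathsf h_iR_{i+1}\cdots R_{N-1}\delta_L$. This primitive has size $O(\prod_i\min(y_i,1)^{1/2}\max(y_i,1)^C)$ for some $C$, and so does $\delta_L$. Since $\pi_0$ is tempered, $\omega$ has size $O(e^{\varepsilon|t|}\prod_i(1+y_i)^{-C'})$ for all $\varepsilon>0$ and $C'$ (\cite[Chapter 15]{wa}). Stokes' theorem gives the first identity.

Choose the cut-off functions for $H$ so far out that $\widetilde\delta_H=\delta_H$ on the support of $\widetilde\delta_L$. Only the term $J=\{1,\dots,N-1\}$ contributes to the second integral. Up to a non-zero factor, the result is
\[
\mathsf z_H\wedge X_1\wedge(c+{\rm ad}X_1)^{-1}\bigl(X_2\wedge(c+{\rm ad}X_2)^{-1}(\cdots\mathsf z_L)\bigr)\in\wedge^{\rm top}\fu .
\]
A term in which some ${\rm ad}X_i$ is applied to some $X_l$ lacks a simple root vector, and so vanishes. We must therefore show that
\begin{equation}\label{eq:det}
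\mathsf z_H\wedge(c+{\rm ad}X_1)^{-1}\cdots(c+{\rm ad}X_{N-1})^{-1}\mathsf z_L\neq0\quad\text{in }\wedge^{\rm top}\fu' .
\end{equation}
Expand each factor in powers of ${\rm ad}X_i$. By weights, just one monomial can contribute. Hence \eqref{eq:det} is a non-zero multiple of $\mathsf z_H\wedge{\rm Ad}(u)\mathsf z_L$, where $u=\exp X_1\cdots\exp X_{N-1}$. By \eqref{eq:dim}, it remains to show that $\fu_H\cap{\rm Ad}(u)\fu_L=0$.

Let $X\in\fu_L$ with ${\rm Ad}(u)X\in\fu_H$. Then $X$ commutes with $\theta$ and with $u^{-1}\theta u$, hence with $u'=\theta u^{-1}\theta u$. The matrix $u'$ is upper unipotent, and all its entries just above the diagonal equal $2$. So the column vector ${}^te$ is cyclic for $u'$. As $X$ kills ${}^te$, we get $X=0$.
\end{proof}

\subsection{Tempered closed forms}
\begin{lem}\label{lem:harm}
Let $\phi\in\cH_{-k}$ be a smooth closed $\psi$-form of degree $b$. There is $c\in\C$ such that $\int\phi\wedge\phi'=c\int\omega\wedge\phi'$ for every rapid closed $\psi^{-1}$-form $\phi'$ of complementary degree.
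\end{lem}
\begin{proof}
\emph{A spectral gap.} Since $U$ is amenable, $L^2(U\backslash G^1,\psi)$ is tempered. By Kuga's lemma, $\cD^2$ is minus the Casimir operator. The irreducible tempered representations which share a $K$-type with $\wedge^{b-1}\fp$ occur in finitely many unitarily induced families. On each family, $\cD^2$ acts by $c_0+|s|^2$, where $s$ is the inducing parameter and $c_0\geq0$. We have $c_0\neq0$, because tempered representations have no cohomology below degree $b$ (\cite[III.5]{bw}). So there is an even function $q\in C_c^\infty(\R)$, equal to $1$ near $0$, with
\begin{equation}\label{eq:gap}
q(\cD)=0\quad\text{in degree }b-1 .
\end{equation}

\emph{Removing the rest of the spectrum.} On $A$, the operator $\cD$ is symmetric, of first order, and has constant symbol. Hence it is essentially self-adjoint and $e^{\ii s\cD}$ has finite propagation speed \cite{ch}. In particular, the norm of $e^{\ii s\cD}$ on each $\cH_l$ grows at most polynomially in $s$. Put $q_1(x)=(1-q(x))/x^2$. The Fourier transforms of $q$ and $q_1$ are bounded and rapidly decreasing. So $q(\cD)$ and $q_1(\cD)$ preserve every $\cH_l$, and they preserve rapid forms.

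For $\phi'$ as in the statement,
\[
\phi'=q(\cD)\phi'+d\bigl(d^*q_1(\cD)\phi'\bigr).
\]
The closed form $\phi$ pairs to zero with the differential of a rapid form. Thus $\phi_0=q(\cD)\phi\in\cH_{-k}$ is closed, and $\int\phi\wedge\phi'=\int\phi_0\wedge\phi'$. We shall show that $\phi_0\in\C\omega$.

\emph{The infinitesimal character.} Let $\mathfrak g=\mathfrak{sl}_N$ and $\mathfrak k={\rm Lie}\,K$. Let $\mathfrak z$ be a central element of $\mathcal U(\mathfrak g)$ which kills the trivial representation. It acts null-homotopically on the projective resolution $\mathcal U(\mathfrak g)\otimes_{\mathcal U(\mathfrak k)}\wedge^\bullet\fp$ of $\C$. Hence $\mathfrak z=d\mathsf k+\mathsf kd$ on forms, where $\mathsf k$ is an invariant differential operator of degree $-1$. The operator $\mathsf k$ commutes with $q(\cD)$, which is a function of the Casimir operator. By \eqref{eq:gap}, $\mathsf k\phi_0=0$ as a distribution. Therefore $\mathfrak z\phi_0=0$.

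In particular $\phi_0$ is smooth. Its coefficient functions on $G^1$ generate a $(\mathfrak g,K)$-module $\mathcal M$ of finite length with infinitesimal character $\rho$.

\emph{Temperedness.} By Harish-Chandra's lemma, each coefficient is fixed by convolution with some element of $C_c^\infty(G^1)$. So $(1+|t|)^{-k}W$ is square integrable for every $W\in\mathcal M$. Let $W'$ be a $K$-finite Whittaker function which is compactly supported modulo $U$. Right translation by $g$ changes $1+|t|$ by a factor $O(1+\log\|g\|)$. We apply the bound of \cite{chh} in the tempered representation $L^2(U\backslash G^1)$ to $K$-invariant majorants of $(1+|t|)^{-k}|W|$ and $(1+|t|)^k|W'|$. This gives
\[
|\langle gW,W'\rangle|\ll(1+\log\|g\|)^k\,\Xi_{\rm HC}(g),
\]
where $\Xi_{\rm HC}$ is Harish-Chandra's function. The functions $W'$ separate the points of the admissible module $\mathcal M$, so they give all its $K$-finite functionals. Hence every constituent of $\mathcal M$ is tempered.

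\emph{Conclusion.} The irreducible tempered representations of $G^1$ with infinitesimal character $\rho$ are the constituents of $\pi_0|_{G^1}$. Under Beilinson--Bernstein localization they are supported on closed $K_\C$-orbits. Equivariant $D$-modules with such support are semisimple, by Kashiwara's theorem. So $\mathcal M$ is semisimple.

Each summand lies in a weighted $L^2$-space, and evaluation at $1$ is a non-zero continuous Whittaker functional on its smooth completion. By uniqueness of Whittaker models, $\mathcal M$ is zero or the $K$-finite Whittaker model of $\pi_0^+$. Hence $\phi_0\in{\rm Hom}_K(\wedge^b\fp,\pi_0^+)=\C\omega$.
\end{proof}

\subsection{Evaluation of the local integral}\label{sec:archint}
Let $\fp_H$ be the space of symmetric matrices in ${\rm Lie}\,H$. It has dimension $b+m$. Regard $v\mapsto\tau|_{x=v}$ as a cochain of degree $m$ with values in Schwartz functions on $V(\R)$. Evaluating $\omega^\delta\wedge\tau$ on a generator of $\wedge^{\rm top}\fp_H$ gives a finite sum $\Xi_0=\sum W_f\otimes\Phi$, with $f\in I(\nu_0)$. Write $\Delta_{a,j}=\sum P\otimes Q$, with $P\in\cF_\lambda$ and $Q$ a polynomial on $V$. The tensor which occurs in Proposition \ref{prop:meas} is
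\[
\Xi_{a,j}=\sum\sum W_{fP}\otimes\Phi Q .
\]
For admissible $\alpha$ and critical $\beta$ we have $\chi_{\alpha,\beta}=\chi_0\kappa_{a,j}$, where
\[
\chi_0(h)=\sgn(\det h_+)^{m+\delta}\,\sgn(\det h_-)^{n+1+\delta}.
\]

\begin{prop}\label{prop:inf}
The function $Z(\Xi_{a,j},\chi)$ is holomorphic at $\chi=\chi_0\kappa_{a,j}$. Its value there is
\[
C_\infty\,\chi(h_0)\prod_{(i,l)\in\mathcal P}\frac{\Gamma(k_{il})}{(2\pi\ii)^{k_{il}}},
\]
where $C_\infty\neq0$ is independent of $j$.
\end{prop}
\begin{proof}
We first show that $Z(\Xi_0,\chi_0)$ is finite and non-zero. By Section \ref{sec:set}, all one-dimensional summands of the two twisted parameters of $\pi_0$ in Theorem \ref{thm:jls} (2) equal $\sgn$. So the $L$-factors on both sides are finite, and the $\gamma$-factors are finite and non-zero. It therefore suffices to show that the left side of that functional equation is non-zero.

The group ${\rm O}(m)\times{\rm O}(n)$ acts on $\wedge^{\rm top}\fp_H$ by $(\det h_+)^{m-1}(\det h_-)^{n-1}$. It acts on $\tau$ by $\det h_+$ and on $\omega^\delta$ by $(\det h)^\delta$. The product of these signs is $\chi_0$. So the integrand is right invariant under this group. By \eqref{eq:thom}, the integral is a non-zero multiple of
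\[
\int\widetilde\omega\wedge e^{-2\pi|eh|^2}\bigwedge_ld(eh\,{}^th)_l ,
\]
taken over $U_H\backslash H/({\rm O}(m)\times{\rm O}(n))$. Here $l$ runs over the coordinates of $V$, and $\widetilde\omega$ is the analogue of $\omega$ for $\pi_0^\vee$ and $\psi^{-1}$.

Write $h=ua$ and $s=a_N^2$. Then $eh\,{}^th=s(x,1)$, where $x$ lists the $m-1$ free entries in the last column of $u\in U_H$. So the second factor is $\pm e^{-2\pi s}s^{m-1}ds\wedge dx$. Integration over the centre removes $s$. What remains is a non-zero multiple of $\int_A\iota_{\mathsf z_L}\widetilde\omega$. This is non-zero by Theorem \ref{thm:nv}, applied with $\psi^{-1}$ in place of $\psi$.

We now pass to general weight. Let $\nu$ and $\chi$ vary in the components of $\nu_0$ and $\chi_0$, keeping each $f|_{{\rm O}(N)}$ fixed. We have $\Delta_{a,j}(zh,v_0h)=\kappa_{a,j}(h)^{-1}$. Hence the open orbit integrals for $(\Xi_0,\nu,\chi)$ and for $(\Xi_{a,j},\nu\lambda,\chi\kappa_{a,j})$ have the same integrand.

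For each pair $(f,\Phi)$, this integral converges absolutely on the two tubes supplied by Theorem \ref{thm:jls} (3). By H\"older's inequality it converges, and is holomorphic, on their convex hull. We obtain an identity of meromorphic functions
\[
Z(\Xi_{a,j},\chi\kappa_{a,j})=\frac{\mathbf g(\nu,\chi)}{\mathbf g(\nu\lambda,\chi\kappa_{a,j})}\,Z(\Xi_0,\chi).
\]
Evaluate the ratio at $(\nu_0,\chi_0)$ by means of \eqref{eq:shift}. Each $\gamma$-factor contributes $(2\pi\ii)^{k'-k}\Gamma(k)/\Gamma(k')$. For $(i,l)\in\mathcal P$ we have $k=k_{il}$ and $k'=N+1-i-l$. For the standard factor with index $i\leq n$ we have $k'=n+1-i$ and $k=k'+\lambda_i+a$, which do not involve $j$. All these integers are positive. The sign is $\chi(h_0)$ times a constant, where $\chi$ is now the character in the statement. This proves the proposition.
\end{proof}

\begin{thebibliography}{CHH}
\bibitem[BKL]{bkl} A. Beilinson, G. Kings, A. Levin, \emph{Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields}, Math. Ann. 371 (2018).
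\bibitem[BCG]{bcg} N. Bergeron, P. Charollois, L. Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $\GL_N(\Z)$}, Jpn. J. Math. 15 (2020).
\bibitem[Bo]{bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Birkh\"auser, 1981.
\bibitem[BW]{bw} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[BF]{bf} D. Bump, S. Friedberg, \emph{The exterior square automorphic $L$-functions on $\GL(n)$}, Israel Math. Conf. Proc. 3 (1990).
\bibitem[Ch]{ch} P. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. 12 (1973).
\bibitem[Cl]{cl} L. Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem[Co]{co} J. Coates, \emph{On $p$-adic $L$-functions attached to motives over $\Q$, II}, Bol. Soc. Brasil. Mat. 20 (1989).
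\bibitem[CPR]{cpr} J. Coates, B. Perrin-Riou, \emph{On $p$-adic $L$-functions attached to motives over $\Q$}, Adv. Stud. Pure Math. 17 (1989).
\bibitem[CHH]{chh} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. reine angew. Math. 387 (1988).
\bibitem[Fr]{fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ec. Norm. Sup. 31 (1998).
\bibitem[JS]{js} H. Jacquet, J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).
\bibitem[JLS]{jls} Y. Jin, D. Liu, B. Sun, \emph{On local Bump--Friedberg integrals}, arXiv:2612.07014.
\bibitem[LLS]{lls} J.-S. Li, D. Liu, B. Sun, \emph{Period relations for Rankin--Selberg convolutions for $\GL(n)\times\GL(n-1)$}, Compos. Math. 160 (2024).
\bibitem[Liu]{liu} D. Liu, \emph{Eisenstein--Kronecker classes and $p$-adic Rankin--Selberg $L$-functions}, arXiv:2612.50575.
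\bibitem[LS]{ls} D. Liu, B. Sun, \emph{Relative completed cohomologies and modular symbols}, preprint.
\bibitem[LW1]{lw2} D. Loeffler, C. Williams, \emph{$p$-adic Asai $L$-functions of Bianchi modular forms}, Algebra Number Theory 14 (2020).
\bibitem[LW2]{lw3} D. Loeffler, C. Williams, \emph{$p$-adic $L$-functions for $\GL(3)$}, arXiv:2111.04535.
\bibitem[Ma]{ma} N. Matringe, \emph{On the local Bump--Friedberg $L$-function}, J. reine angew. Math. 709 (2015).
\bibitem[Na]{na} K. Namikawa, \emph{A construction of $p$-adic Asai $L$-functions for $\GL_2$ over CM fields}, arXiv preprint, 2019.
\bibitem[RS]{rs} A. Raghuram, F. Shahidi, \emph{On certain period relations for cusp forms on $\GL_n$}, Int. Math. Res. Not. (2008).
\bibitem[Su]{sun} B. Sun, \emph{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. 30 (2017).
\bibitem[Wa]{wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
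\end{thebibliography}

\end{document}
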